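\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem*{theo}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\lcs}{\operatorname{lcs}}

\begin{document}
\title[Kolmogorov diffeomorphisms of the three-torus]{The Isomorphism Problem of Ergodic Theory Embeds into Kolmogorov Diffeomorphisms of the Three-Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An area-preserving surface diffeomorphism with the Kolmogorov property is Bernoulli. Such diffeomorphisms are therefore classified by entropy, and any two are Kakutani equivalent. We prove that one dimension higher they are as hard to classify as arbitrary ergodic transformations.

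To every ergodic automorphism $T$ we assign, in a Borel way, a volume-preserving $C^\infty$ Kolmogorov diffeomorphism $f_T$ of the three-torus. Two of these are isomorphic if and only if they are Kakutani equivalent, and this happens if and only if the original automorphisms are isomorphic. The assignment also preserves and reflects the factor relation. Hence neither isomorphism nor Kakutani equivalence of Kolmogorov diffeomorphisms of $\T^3$ is Borel or classifiable by countable structures. The same holds for smooth flows of positive entropy on $\T^4$ up to time change. Both dimensions are optimal.
\end{abstract}
\maketitle

\section{Introduction}

Von Neumann \cite{Ne} asked for a classification of measure-preserving systems up to isomorphism, and Kakutani \cite{Kt} raised the corresponding problem for flows up to time change. The second problem amounts to classifying ergodic automorphisms up to isomorphism of first return maps, the relation now called Kakutani equivalence. Both problems are solved for Bernoulli shifts \cite{Or,ORW}, and both are intractable in general. Hjorth \cite{Hj} and Foreman and Weiss \cite{FW04} showed that isomorphism of ergodic automorphisms is not classifiable by countable structures. Foreman, Rudolph and Weiss \cite{FRW} showed that it is a complete analytic set, and Foreman and Weiss \cite{FW22} extended this to surface diffeomorphisms. Gerber and Kunde \cite{GK} proved that Kakutani equivalence is complete analytic, again even for surface diffeomorphisms.

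Non-Borelness concerns a set of pairs and does not compare one classification problem with another. That comparison is made by Borel reducibility. The problem list \cite{Pr} asks where Kakutani equivalence lies in this ordering, and in particular whether it is classifiable by countable structures.

The smooth examples in \cite{FW22,GK} have zero entropy. For chaotic systems of low dimension the known results point toward classification. By Pesin theory \cite{Pe}, a Kolmogorov diffeomorphism (or $K$-diffeomorphism) of a surface is Bernoulli. Non-Bernoulli $K$-diffeomorphisms in dimension five come from constructions of Katok \cite{Ka80} and Rudolph \cite{Ru88}. Kanigowski, Rodriguez Hertz and Vinhage \cite{KRV} found examples in dimension four. In dimension three the $K$ property implies the Bernoulli property in special classes \cite{PTV}, and the general question is posed in \cite{PTV,KRV,GKK}. Gerber and Kunde \cite{GKK} proved that isomorphism and Kakutani equivalence of $K$-diffeomorphisms of $\T^5$ are complete analytic. They note that in dimension four not even an uncountable family of non-isomorphic examples with equal entropy was known.

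We show that the entire isomorphism problem is already present in dimension three. Write $\cong$ for isomorphism and $\sim$ for Kakutani equivalence.

\begin{theo}
There is a Borel map $T\mapsto f_T$ from the ergodic automorphisms to the volume-preserving $C^\infty$ $K$-diffeomorphisms of $\T^3$ such that
\[
T\cong T'\iff f_T\cong f_{T'}\iff f_T\sim f_{T'}.
\]
\end{theo}

Here $T$ is arbitrary and may have infinite entropy. The theorem determines the Borel reducibility degree of isomorphism of $K$-diffeomorphisms of $\T^3$. It implies the non-classifiability up to Kakutani equivalence proved in \cite{GK}, and it answers negatively the question from \cite{Pr} on countable structures. The existence of non-Bernoulli $K$-diffeomorphisms in dimension three is a special case.

Several ideas are borrowed. The symbolic part uses the patterns of Feldman \cite{Fe} and the method of finite codes from \cite{ORW}, as do \cite{GK,GKK}. Long repetitions make symbolic systems smoothly realizable, as in the Anosov--Katok method \cite{AK} and its use in \cite{FW22}. Our source of hyperbolicity is Katok's map \cite{Ka79}. Cancelling hyperbolicity by exchanging stable and unstable directions goes back to Ma\~n\'e and Bochi \cite{Bo}. Our plugs are a volume-preserving, quantitative relative of the plugins of Berger, Gourmelon and Helfter \cite{BGH}, who realize large maps as renormalizations of maps near the identity; see also \cite{BT}. The main new ingredients are an exponentially sharp plug and a renormalization scheme in which all transition errors cancel exactly.

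\section{Preliminaries}

\subsection{Terminology}
Let $\mathcal E$ be the Polish space of ergodic automorphisms of $[0,1]$ with Lebesgue measure. The first return map of $T$ to a set $C$ is $T_C$, and $T\sim T'$ means that $T_C\cong T'_{C'}$ for some sets of positive measure. An automorphism is $K$ if its Pinsker algebra is trivial. Let $\mathcal K$ be the set of $K$-diffeomorphisms in the space of volume-preserving $C^\infty$ diffeomorphisms of $\T^3$. An equivalence relation $E$ is \emph{Borel reducible} to $F$ if there is a Borel map $\varphi$ with $xEy\Leftrightarrow\varphi(x)F\varphi(y)$.

\subsection{Diagrams and adic maps}
A \emph{type} consists of finite sets $V_i$ ($i\ge0$), whose cardinalities are nondecreasing powers of $2$, and integers $D_i\ge2$. A \emph{diagram} of this type assigns to each $v\in V_{i+1}$ a word of length $D_i$ over $V_i$. We require that all letters of $V_i$ occur equally often in these words taken together. The diagrams of one type form a compact space.

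Given integers $l_i\ge1$, replace each letter of each word by $l_i$ copies of itself. Put $J_i=l_iD_i$ and $H_i=J_0\cdots J_{i-1}$. A \emph{path} is a sequence $(v_i,p_i)_{i\ge0}$ in which $0\le p_i<J_i$ and $v_i$ is the letter in position $p_i$ of the lengthened word of $v_{i+1}$. The path space $\Sigma$ carries the measure for which $(v_i,p_0,\dots,p_{i-1})$ is uniformly distributed for every $i$.

The \emph{adic map} $S$ adds one to the sequence of positions $(p_i)$, with carry, and recomputes the letters up to the last position changed. Up to a null set, two paths lie on one orbit exactly when they agree from some index on. An \emph{$i$-block} is a maximal orbit segment on which all $(v_j,p_j)$ with $j\ge i$ are constant. It has length $H_i$, and $v_i$ is its \emph{label}.

\subsection{Results from smooth ergodic theory}
We call a set \emph{$su$-saturated} if it agrees mod $0$ with a union of stable manifolds and also with a union of unstable manifolds.

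\begin{fact}[\cite{Pe}]\label{f:P}
Suppose that an area-preserving $C^\infty$ diffeomorphism of a closed surface has nonzero exponents almost everywhere on an invariant set. Then this set is covered mod $0$ by countably many sets of positive measure, on each of which every $su$-saturated set is null or conull. This is the Hopf argument on small pieces of Pesin blocks, so it also holds on covering spaces.
\end{fact}

\begin{fact}[{\cite[Section 4]{KB}}]\label{f:KB}
Suppose that an area-preserving $C^\infty$ diffeomorphism of a closed surface has a continuous, strictly invariant cone field on a connected invariant open set. Then its restriction to that set has nonzero exponents and is Bernoulli.
\end{fact}

\begin{fact}[{\cite[Theorem B]{LY}}]\label{f:LY}
For a measure-preserving $C^2$ diffeomorphism of a closed manifold, every set in the Pinsker algebra is $su$-saturated.
\end{fact}

\subsection{A reversible Bernoulli map}
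Let $\T=\R/\Z$, $\A=[-1,1]\times\T$ and $\tilde\A=[-1,1]\times\R$, with coordinates $(\rho,\theta)$. Put $R_t(\rho,\theta)=(\rho,\theta+t)$.

\begin{lem}\label{l:g}
There is an area-preserving $C^\infty$ diffeomorphism $g$ of $\A$, with a lift to $\tilde\A$ also denoted by $g$, such that:
\begin{enumerate}
\item the lift extends smoothly by the identity to $|\rho|>1$;
\item $R_{1/2}\,g\,R_{-1/2}=g^{-1}$;
\item $g$ is Bernoulli on $\A$;
\item every $su$-saturated subset of $\tilde\A$ is null or conull.
\end{enumerate}
\end{lem}

\begin{proof}
We follow \cite{Ka79} and keep track of a symmetry. The automorphism $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ of $\T^2$ fixes the four half-integer points, and the quarter turn $Q$ conjugates it to its inverse. Near each of these points, in orthonormal eigencoordinates $y$, it is the time-one map of a field $\chi(y_1,-y_2)$ with $\chi>0$.

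Choose a smooth convex function $\beta(I)$ that is flat at $0$, positive for $I>0$, and has slope $2$ outside a small interval. Define $\psi$ by $\beta'=2\psi(\beta)$ and multiply the four fields by $\psi(|y|^2)$. The modified map preserves $dy_1dy_2/\psi$, commutes with $-\id$, and is reversed by $Q$. In polar coordinates with $|y|^2=\beta(I)$, the area form is $dI\,d\vartheta$ and the Hamiltonian is $\frac\chi2\beta(I)\sin2\vartheta$, which is flat at $I=0$.

Divide by $-\id$. At the two points fixed by $Q$, add the boundary circle $I=0$. At the other two, use the coordinate $\sqrt I e^{2i\vartheta}$. We obtain a smooth map of an annulus, infinitely tangent to the identity at the boundary and reversed by a free involution. Moser's theorem \cite{Mo}, applied to the quotient by the involution, identifies the annulus with $\A$ and the involution with $R_{1/2}$. The lift that is the identity at $\rho=-1$ satisfies (2). At $\rho=1$ it is some $R_j$, and (2) gives $j=-j$. This proves (1).

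Along the linearized flow, the derivative of $\xi_1^2-\xi_2^2$ is $2\chi(\psi|\xi|^2+2\psi'\langle y,\xi\rangle^2)>0$. So the cones $|\xi_2|\le|\xi_1|$ are strictly invariant off the singular points. By Fact~\ref{f:KB}, $g$ and its lifts to all finite covers of $\A$ are Bernoulli.

By Fact~\ref{f:P}, the algebra of $su$-saturated subsets of $\tilde\A$ is atomic. Both $g$ and $R_1$ permute its atoms. Since $g$ is mixing on $\A$, the atoms form a single $R_1$-orbit, which we identify with $\Z/q\Z$, $q\ge0$. If $q\ne1$, choose a divisor $q'>1$ of $q$. The lift of $g$ to the $q'$-fold cover then permutes a partition into $q'$ sets, which contradicts mixing.
\end{proof}

By Smale's theorem \cite{Sm} and Moser's theorem, for each $c>2$ we can join $\id$ to $g$ by an isotopy $g_t$ of area-preserving diffeomorphisms supported in $|\rho|<c/2$. We fix one such isotopy for each $c$.

\section{Main Results}

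\subsection{Statement of results}

\begin{thm}\label{t:main}
There is a Borel map $T\mapsto f_T$ from $\mathcal E$ to $\mathcal K$ such that for all $T,T'\in\mathcal E$:
\begin{enumerate}
\item if $T\cong T'$, then $f_T\cong f_{T'}$;
\item if $f_T\sim f_{T'}$, then $T\cong T'$;
\item $T'$ is a factor of $T$ if and only if $f_{T'}$ is a factor of $f_T$;
\item $f_T$ and $f_{T'}$ have the same entropy.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:main}
Isomorphism on $\mathcal K$ is Borel bireducible with isomorphism on $\mathcal E$. Isomorphism and Kakutani equivalence on $\mathcal K$ are complete analytic sets, and neither is classifiable by countable structures.
\end{cor}

\begin{proof}
A fixed measure isomorphism $\T^3\to[0,1]$ reduces isomorphism on $\mathcal K$ to isomorphism on $\mathcal E$. Theorem~\ref{t:main} reduces the latter to both relations on $\mathcal K$. These relations are analytic \cite{GKK}, so the remaining claims follow from \cite{FRW} and \cite{Hj,FW04}. Completeness under Borel maps and under continuous maps are equivalent \cite{Ke}.
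\end{proof}

Part (3) transfers counterexamples of abstract ergodic theory to $\mathcal K$. For instance, the examples in \cite{Ru79} give two $K$-diffeomorphisms of $\T^3$ that are factors of each other but are not Kakutani equivalent. Flows are treated in Section~\ref{s:flows}.

The smooth part of the proof is the following realization result.

\begin{prop}\label{p:real}
For each type there are integers $l_i\ge 1$, functions $e(s)\ge1$ and $\varpi(\omega,s)\ge1$, and a continuous map $\mathcal D\mapsto f_{\mathcal D}$ from the diagrams of this type to the volume-preserving $C^\infty$ diffeomorphisms of $\T^3$, with the following properties.
\begin{enumerate}
\item The integer-valued functions $e$ and $\varpi$ depend on $s\in\Sigma$ only through its positions, and they do not depend on $\mathcal D$. Moreover, $e(s)$ is determined by $p_0,\dots,p_i$, where $i$ is the first index with $p_i<J_i-1$.
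\item $f_{\mathcal D}$ is isomorphic to the tower of height $\varpi$ over the map $\Psi(\omega,s)=(g^{e(s)}\omega,Ss)$ of $\A\times\Sigma$.
\item If $S$ is ergodic, then $f_{\mathcal D}$ is $K$.
\end{enumerate}
\end{prop}

\subsection{Outline of the proof}
In Section~\ref{s:F} we encode every $T\in\mathcal E$ by a diagram of one fixed type. Its adic map is a skew product with fiber $T$ over a ``clock'' made of Feldman patterns. In Section~\ref{s:N} we show that a Kakutani equivalence must respect the labels of the clock, and we recover $T$ from this.

Sections~\ref{s:P}--\ref{s:K} prove Proposition~\ref{p:real}. Positive entropy uses two dimensions, so the adic map must act in the one that remains. We view the manifold as a stack of annuli, called cards, on which $g$ acts. To reorder the stack we must tear the cards at the cuts, and this is harmless only where $g$ has been switched off. The identity $R_{1/2}g^\nu R_{-1/2}g^\nu=\id$ provides the switch.

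Cards near a cut meet a partly operated switch, and we have no control over the resulting map. We make the transition so sharp that an orbit meets it at most once in each crossing. The maps met on entering and on leaving a switched-off region then cancel. This gives an exact model at every scale. Finally, a covering construction delays each point according to its winding around the cards, which produces the $K$ property.

\section{Feldman Patterns}\label{s:F}

Put $K_i=2^{i+1}$, $N_i=K_i^2$, $\mathcal A_i=\{1,\dots,N_i\}$ and $D_i=K_i^{4N_{i+1}+4}$. To $a\in\mathcal A_{i+1}$ assign the word
\[
\pi_a=\bigl(1^{K_i^{4a}}\,2^{K_i^{4a}}\cdots N_i^{K_i^{4a}}\bigr)^{K_i^{4(N_{i+1}-a)+2}}
\]
of length $D_i$ over $\mathcal A_i$. The path space of this diagram, for a given sequence $(l_i)$, is the \emph{clock}. We write $a_i$ for its labels. An $(i+1)$-block with label $a$ consists of \emph{$i$-runs}, each made of $r_a=l_iK_i^{4a}$ consecutive $i$-blocks with the same label. The labels of successive runs advance cyclically through $\mathcal A_i$.

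For $m\le i$ and $a\in\mathcal A_i$, read the labels $a_m$ along an $i$-block with label $a$, and repeat this string periodically. Call the result $W_i^m(a)$. Let $\lcs$ denote the length of a longest common subsequence.

\begin{lem}\label{l:sep}
If $a\ne a'$ and $u,v$ are finite substrings of $W^m_i(a)$ and $W_i^m(a')$, then
$\lcs(u,v)\le 3N_m^{-1}(|u|+|v|+H_i)$.
\end{lem}

\begin{proof}
We prove by induction that $\lcs(u,v)\le\delta_i(|u|+|v|)+H_i/N_m$, where $\delta_i=\sum_{m\le j<i}2/N_j$. For $i=m$ the left side is zero. Let $a<a'$ belong to $\mathcal A_{i+1}$ and fix a monotone matching of $u$ with $v$. It splits into matchings between pairs of substrings, each lying in one $i$-run. There are at most $(|u|+|v|)/(N_i^2H_i)+4$ such pairs. The pairs with different labels contribute at most $(\delta_i+N_i^{-2})(|u|+|v|)+4H_i/N_m$.

Each run of $v$ is matched into a substring $u'$ of $u$, and these substrings are disjoint. At most $|u'|/N_i+r_aH_i$ positions of $u'$ lie in runs with a prescribed label. Since $v$ meets at most $|v|/(r_{a'}H_i)+2$ runs, the pairs with equal labels contribute at most $(|u|+|v|)/N_i+2H_{i+1}/N_i^2$. The two bounds add up to the claim for $i+1$.
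\end{proof}

Let $\bar a\in\{0,1\}$ be the parity of $a$, and put $c_i=\sum_{j<i}\bar a_j$. For $T\in\mathcal E$, let $\Sigma_T$ be the product of the clock with $[0,1]$. If $x$ is the second coordinate, put $x_i=T^{-c_i}x$. Define $S_T$ by applying the adic map to the clock and changing $x$ so that $x_i$ is unchanged for all large $i$. This is a skew product whose cocycle takes values in the powers of $T$.

\begin{lem}\label{l:01}
Let $F$ be a measurable function on $\Sigma_T$ that takes equal values at any two points of an orbit whose $c_i$ agree for all large $i$. Then $F$ is a function of $x$. In particular, $S_T$ is ergodic.
\end{lem}

\begin{proof}
Given $a_{i+1}$, the position $p_i$ is specified by $a_i$ and an index $o_i$ that says which occurrence of $a_i$ is meant. The variables $\bar a_i$, $\lceil a_i/2\rceil$ and $o_i$ ($i\ge0$) are independent and uniform, and they determine the clock. For fixed $x$, the function $F$ is invariant under finitely many changes of the last two kinds of variables and under finite permutations of the $\bar a_i$. The zero--one laws of Kolmogorov and of Hewitt and Savage give the first claim. If $F$ is invariant, changing a single $\bar a_i$ shows that $F(Tx)=F(x)$.
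\end{proof}

\begin{lem}\label{l:diag}
There are a type and a Borel map $T\mapsto\mathcal D(T)$ into the diagrams of that type such that, for every $(l_i)$, the adic map of $\mathcal D(T)$ is isomorphic to $S_T$ by a map that preserves positions. This adic map has zero entropy.
\end{lem}

\begin{proof}
Let $\mathcal B_i$ be the partition of $[0,1]$ into $2^i$ equal intervals. We build partitions $\mathcal P_i$ into sets of equal measure, starting with the trivial partition. The partition
\[
\mathcal R_i=\mathcal P_i\vee T^{-1}\mathcal P_i\vee\bigvee_{c=0}^{i+1}T^{-c}\mathcal B_{i+1}
\]
has at most $n_i=|\mathcal P_i|^22^{(i+1)(i+2)}$ atoms. Order $[0,1]$ first by these atoms and then in the usual way, and cut it into $2^in_i$ consecutive sets of equal measure. This is $\mathcal P_{i+1}$. All but a proportion $2^{-i}$ of its atoms are \emph{good}, meaning contained in an atom of $\mathcal R_i$.

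For a good atom $P$ and $\epsilon\in\{0,1\}$, let $\phi_\epsilon(P)$ be the atom of $\mathcal P_i$ containing $T^\epsilon P$. No value is taken more than $|\mathcal P_{i+1}|/|\mathcal P_i|$ times. So we can extend $\phi_\epsilon$ to all atoms in such a way that every value is taken exactly this often.

Let $V_i=\mathcal A_i\times\mathcal P_i$. The word of $(a,P)\in V_{i+1}$ is obtained from $\pi_a$ by replacing each letter $a'$ with $(a',\phi_{\bar a'}(P))$. After numbering the atoms, this is a diagram whose type is independent of $T$. It is Borel in $T$ if we always take the first admissible extension of $\phi_\epsilon$.

For a point of $\Sigma_T$, let $P_i$ be the atom containing $x_i$. By the Borel--Cantelli lemma, almost surely $P_{i+1}$ is good and $P_i=\phi_{\bar a_i}(P_{i+1})$ for all large $i$. Hence there is a unique path that has the same positions and has labels $(a_i,P_i)$ for large $i$. The resulting map is equivariant. It preserves measure because $(a_i,P_i,p_0,\dots,p_{i-1})$ is uniform for each $i$. It is injective because, for large $i$, the clock and $P_i$ determine the atom of $\mathcal B_i$ containing $x=T^{c_i}x_i$. The entropy is zero because $\log|V_i|=O(2^i)=o(H_i)$.
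\end{proof}

Apply Proposition~\ref{p:real} to this type. It fixes $(l_i)$, $e$ and $\varpi$, and we define
\[
f_T=f_{\mathcal D(T)}.
\]
By Lemmas~\ref{l:01} and~\ref{l:diag}, $f_T\in\mathcal K$. Identify $g$ with the shift $\mathrm{sh}$ on a space of independent, identically distributed sequences $b$. Then $f_T$ is a tower over the ergodic map
\[
\Psi_T(b,s)=(\mathrm{sh}^{e(s)}b,S_Ts),
\]
whose space we call $\Omega_T$.

\section{Proof of Non-Kakutani Equivalence}\label{s:N}

\begin{defn}
A \emph{monotone map} from $\Psi_T$ to $\Psi_{T'}$ is a measurable map $\Theta:C\to\Omega_{T'}$, where $C\subseteq\Omega_T$ has positive measure, with two properties. It pulls null sets back to null sets, and
$\Theta((\Psi_T)_Cy)=\Psi_{T'}^{\alpha(y)}\Theta(y)$ for an integrable function $\alpha:C\to\Z^+$.
\end{defn}

\begin{prop}\label{p:labels}
If $\Theta$ is monotone, then for almost every $y\in C$ we have $a_i(\Theta y)=a_i(y)$ for all large $i$.
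\end{prop}

\begin{proof}
\emph{Step 1: a finite code.} Put $\alpha=0$ off $C$. Choose $L\ge2$ such that $C$ has measure at least $2/L$ and $\int\alpha\le L/2$. Choose $m$ with $N_m>54L^2$. Let $\xi(y)=a_m(\Theta y)$ on $C$ and $\xi=*$ elsewhere. There is a function $\xi_0$ that differs from $\xi$ on a set of measure less than $1/(100L)$ and depends only on $b_{-R},\dots,b_R$ and $(a_{i_0},x_{i_0},p_0,\dots,p_{i_0-1})$, for some $R$ and $i_0$.

Let $G$ be the set of $y$ such that every orbit segment $I$ through $y$ of length at least $R_0$ satisfies
\begin{equation}\label{e:G}
|I\cap C|\ge|I|/L,\qquad\sum_I\alpha\le L|I|,\qquad|I\cap\{\xi\ne\xi_0\}|\le|I|/(50L).
\end{equation}
For large $R_0$, the ergodic theorem shows that $G$ has measure greater than $0.99$. From now on $i$ is large.

\emph{Step 2: guessing the label of the image.} For an $i$-block $I$ in $\Omega_T$, let $z$ be the string of values of $\xi_0$ along $I$, with the symbols $*$ deleted. Call $a\in\mathcal A_i$ a \emph{candidate} if $|z|\ge H_i/(2L)$ and $\lcs(z,u)>\frac23|z|$ for some substring $u$ of $W_i^m(a)$ of length at most $LH_i$. Two different candidates would give strings $u,u'$ with $\lcs(u,u')\ge H_i/(6L)$, contrary to Lemma~\ref{l:sep}. Let $\chi(I)$ be the candidate if there is one, and $*$ otherwise. By \eqref{e:G}:
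\begin{equation}\label{e:guess}
\text{if $I$ meets $G$ and $\Theta(I\cap C)$ lies in one $i$-run, then $\chi(I)$ is its label.}
\end{equation}

\emph{Step 3: the guesses are statistically periodic.} Let $I_0,\dots,I_{J-1}$, with $J=J_i$, be the $i$-blocks of the $(i+1)$-block containing $y=(b,s)$. Put $\chi_t=\chi(I_t)$, $K=K_i$ and $a=a_{i+1}(y)$, and condition on $s$.

The guess $\chi_t$ depends on an interval of coordinates of $b$. Since $e\ge1$, these intervals are disjoint for non-adjacent blocks. Two of the blocks with the same label also have the same $x_i$. By Proposition~\ref{p:real}(1), their guesses therefore have the same distribution.

For $a'\ne a$ in $\mathcal A_{i+1}$, put $d_1=r_{a'}/K$ and $d_2=Kr_{a'}$. Let $\mathcal T$ be the set of $t<J-d_2$ for which $I_t$, $I_{t+d_1}$ and $I_{t+d_2}$ have the same label. If $a<a'$, then the period $N_ir_a$ of the labels divides $d_1$ and $d_2$. If $a>a'$, then $d_2\le r_a/K^3$. In both cases $|\mathcal T|\ge(1-2K^{-3})J$. For $t\in\mathcal T$ the variable
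\[
Z_t=\mathbf 1[\chi_t=\chi_{t+d_1}]-\mathbf 1[\chi_t=\chi_{t+d_2}]
\]
has mean zero and is independent of $Z_{t'}$ for all but at most $27$ values of $t'$. By Chebyshev's inequality, $\sum_{\mathcal T}Z_t\ge J/2$ has probability at most $108/J$. Since $\sum_iN_{i+1}/J_i<\infty$, for almost every $y$, all large $i$ and all $a'\ne a$,
\begin{equation}\label{e:cheb}
\sum_{t\in\mathcal T}Z_t<J/2.
\end{equation}

\emph{Step 4: comparison with the image.} For almost every $y\in C$ and all large $i$, the following statements hold. At least $98\%$ of the blocks $I_t$ meet $G$. The image under $\Theta$ of the $(i+1)$-block of $y$ lies in an orbit segment of length $LH_{i+1}$. By the Borel--Cantelli lemma, this segment lies in the $(i+1)$-run of $\Theta y$.

Suppose that $a'=a_{i+1}(\Theta y)\ne a$. In the image segment the $i$-runs have length $r_{a'}H_i$, so it contains at most $LJ/r_{a'}+1$ boundaries between runs. Call $t\in\mathcal T$ \emph{regular} if
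\begin{itemize}
\item each of $I_t$, $I_{t+d_1}$ and $I_{t+d_2}$ meets $G$, and
\item no run boundary separates two points in the image of $I_t\cup\dots\cup I_{t+d_1}$, or two points in the image of $I_{t+d_2}$.
\end{itemize}
Each boundary excludes at most $d_1+2$ values of $t$, so at least $0.9J$ values are regular when $i$ is large.

For regular $t$, \eqref{e:guess} gives $\chi_t=\chi_{t+d_1}$. By \eqref{e:G}, the images of the first points of $I_t\cap C$ and $I_{t+d_2}\cap C$ are between $d_2H_i/L$ and $2Ld_2H_i$ steps apart. For large $i$ this is between $1$ and $N_i-1$ run lengths, so $\chi_t\ne\chi_{t+d_2}$. Thus $Z_t=1$ for every regular $t$. Hence $\sum_{\mathcal T}Z_t\ge0.8J$, contradicting \eqref{e:cheb}.
\end{proof}

\begin{prop}\label{p:rigid}
If there is a monotone map $\Theta$ from $\Psi_T$ to $\Psi_{T'}$, then $T'$ is a factor of $T$. If $\Theta$ has a monotone inverse, then $T\cong T'$.
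\end{prop}

\begin{proof}
For $y\in C$ put $\psi(y)=T'^{\,c_i(y)}x_i(\Theta y)$. By Proposition~\ref{p:labels}, this does not depend on $i$ once $i$ is large. If $y$ and $\tilde y$ lie on one orbit, so do their images. Hence
\begin{equation}\label{e:psi}
\psi(y)=T'^{\,c_i(y)-c_i(\tilde y)}\psi(\tilde y)\quad\text{for all large }i.
\end{equation}
This identity extends $\psi$ to almost all of $\Omega_T$.

We first show that $\psi$ does not depend on $b$. Approximate it in $L^2$ by a function $\psi_0$ of $x$, finitely many clock coordinates and finitely many coordinates of $b$. With probability tending to one, $\Psi_T^{H_i}$ keeps a point in its $i$-run. It then preserves $\psi$, $x$ and the clock coordinates of index less than $i$, and it shifts $b$ by at least $H_i$. For such $s$ and large $i$, the functions $\psi_0$ and $\psi_0\circ\Psi_T^{H_i}$ are conditionally independent given $s$. They are also close in $L^2$. So the conditional variance of $\psi_0$ given $s$ is small, and that of $\psi$ vanishes.

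By \eqref{e:psi} and Lemma~\ref{l:01}, $\psi$ is a function of $x$. Changing one parity $\bar a_i$ gives $\psi\circ T=T'\circ\psi$. The distribution of $\psi$ is $T'$-invariant, and it is absolutely continuous because $\Theta$ pulls null sets back to null sets. By ergodicity it is Lebesgue measure, so $\psi$ is a factor map.

Note that $x_i(\Theta y)=\psi(x_i(y))$ for large $i$. A monotone inverse gives a factor map $\psi'$ with $x_i(y)=\psi'(x_i(\Theta y))$ for large $i$. Then $\psi'\psi=\id$ on a $T$-invariant set of positive measure, and hence almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}, given Proposition~\ref{p:real}]
A factor map or an isomorphism from $T$ to $T'$, applied to the coordinate $x$, gives one from $\Psi_T$ to $\Psi_{T'}$. It preserves the height $\varpi$, so it extends to the towers. This proves (1) and one direction of (3).

If $f_T\sim f_{T'}$, then $\Psi_T$ and $\Psi_{T'}$ have isomorphic first return maps. By Kac's formula, the isomorphism and its inverse are monotone. Proposition~\ref{p:rigid} gives (2).

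Let $\Pi$ be a factor map from $f_T$ to $f_{T'}$. For some $j$, the set $C=\Omega_T\cap(\Pi f_T^j)^{-1}\Omega_{T'}$ has positive measure. The restriction of $\Pi f_T^j$ to $C$ is monotone, since $\alpha$ is at most the return time of $f_T$ to $C$. This completes (3).

Finally, $S_T$ has zero entropy. The formulas of Abramov and Rokhlin give $h(f_T)=h(g)\int e/\int\varpi$, which proves (4).
\end{proof}

\section{Plugs}\label{s:P}

Put $m_n=2^{(2n)!}$ and $q_n=2^{(2n+1)!}$. A quantity depending on $n$ is \emph{tame} if it is $O(q_{n-1}^C)$ for some $C$. It is \emph{negligible} if it is $O(q_{n-1}^{-C})$ for every $C$. For functions and maps these words refer to each $C^d$ norm, with constants that may depend on $d$. Note that $1/m_n$ is negligible, and so is $m_n^C/q_n$ for every $C$.

For $M\in\Z^+$ and $2<c\le3$, let
\[
Y(M,c)=(\R/Mc\Z)\times\T\times\T,
\]
with coordinates $(\rho,v,\theta)$. We call $v$ the \emph{phase}. The $M$ sets $|\rho-jc|\le1$ are the \emph{strips}, and their complement is the \emph{collar}. A \emph{card} is a copy of $\A$ obtained by fixing the phase in one strip. We let $g$ act on every card and fix the collar. For a function $F(\rho,v)$, the map $R_F$ adds $F$ to $\theta$. All maps below have evident lifts to $\theta\in\R$, and \emph{all identities hold for these lifts}.

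In this section $n$ is large, $m=m_n$, and $\eps$ is comparable to $1/q_n$. We assume that $M$, $(c-2)^{-1}$ and the isotopy $g_t$ are tame.

\subsection{Elementary plugs}
Consider the cylinder $(\R/Mc\Z)\times\R\times\T$ with coordinates $(\rho,z,\theta)$, and the translation $\tau_\eps:z\mapsto z+\eps$. Through $v=z/\eps$, a map of $Y(M,c)$ lifted to $v\in\R$ becomes a map of the cylinder that commutes with $\tau_\eps$.

A \emph{plug} in an interval $I$ with \emph{output} $P$ is a volume-preserving diffeomorphism $E$, supported in $\{z\in I\}$, such that
\[
(E\tau_\eps)^jy=\tau_\eps^jPy
\]
for every $y$ to the left of $I$ and all large $j$. Outputs compose when plugs are placed side by side. If $H$ preserves volume, equals $\id$ on the left and equals $P$ on the right, then $E\tau_\eps=H\tau_\eps H^{-1}$ defines a plug with output $P$.

Let $\phi=v+m\rho/c$. The following maps are \emph{elementary}:
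\begin{enumerate}
\item[(a)] $v\mapsto v+\gamma(\rho)$, where $\gamma$ has mean zero and each of its norms is bounded by a power of $m$;
\item[(b)] $R_{b(\rho)}$, where each norm of $b$ is bounded by a power of $m$, and $g^{\pm1}$;
\item[(c)] $(\rho,v)\mapsto\bigl(\rho+\alpha(\phi),\,v-\frac mc\alpha(\phi)\bigr)$, where $\alpha$ is a tame function on $\T$ with mean zero;
\item[(d)] $R_{b(\phi)}$, where $b$ is a tame function on $\T$.
\end{enumerate}
Their inverses are elementary too.

\begin{lem}\label{l:elem}
Let $I\subseteq[0,2]$ be an interval with $1/|I|$ tame. A product of a tame number of elementary maps, with uniform bounds, is the output of a plug $E$ in $I$ such that $E-\id$ is negligible.
\end{lem}

\begin{proof}
By subdividing $I$ we reduce to one factor. Let $\kappa(z)$ be a tame function that passes from $0$ to $1$ well inside the middle third of $I$.

For (a), let $H$ be the time-one map of the Hamiltonian $\eps\kappa(z)\int\gamma$ in the $(\rho,z)$-plane. Then $H-\id$ is negligible. For (b), let $H$ be $R_{\kappa(z)b(\rho)}$ or $g_{\kappa(z)}^{\pm1}$. Then $H\tau_\eps H^{-1}$ differs from $\tau_\eps$ only through the increment $\kappa(z+\eps)-\kappa(z)$, so the difference is negligible.

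For (c) and (d), put $F_0(\rho,z)=(\rho+cz/(m\eps),z)$. It conjugates $\tau_\eps$ to
\[
\tau'(\rho,z)=(\rho+c/m,z+\eps).
\]
It conjugates the desired output $P$ to a map $P'$ of the form (a) or (b), whose defining function has period $c/m$ in $\rho$. Let $H'$ be the map constructed above for $P'$. By periodicity, $H'\tau'H'^{-1}$ equals $\tau'$ outside the middle third, and it is negligibly close to $\tau'$ everywhere.

Choose a tame function $\kappa_1$, supported in the interior of $I$ and equal to $1$ near the middle third. Put
\[
F_1(\rho,z)=\bigl(\rho+cz\kappa_1(z)/(m\eps),z\bigr),\qquad H=F_1F_0^{-1}H'F_0 .
\]
Then $H=\id$ on the left and $H=P$ on the right. Near the middle third, $H\tau_\eps H^{-1}=H'\tau'H'^{-1}$. Elsewhere it equals $F_1\tau_\eps F_1^{-1}$, which differs from $\tau_\eps$ by $c/m$ times a difference quotient of $z\kappa_1(z)$. Both expressions are negligibly close to $\tau_\eps$.
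\end{proof}

\subsection{A sharp switch}
Fix a smooth nondecreasing function $\sigma$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. The \emph{$w$-indicator} of an interval $[t,t']$ in $\T$ is the periodic function given by $\sigma((v-t)/w)-\sigma((v-t')/w)$. The point of the next result is that the number of factors depends only on $\log(1/w)$.

\begin{prop}\label{p:sharp}
Let $w$ be negligible and $\log(1/w)$ tame. Choose an interval of phases for each strip. There is a smooth function $F(\rho,v)$, equal on each strip to half the $w$-indicator of its interval, such that $R_F$ is a product of a tame number of elementary maps.
\end{prop}

\begin{proof}
Put $\eta=(c-2)/3$, $\ell=\log(1/w)$ and $\delta=\eta/(200\ell)$. Let $\varrho$ be a tame odd function of period $c$ with $\varrho(\rho)=\rho$ for $|\rho|\le1+\eta$. Let $Y_t$ be the map $v\mapsto v+t\varrho(\rho)$. We measure $\rho$ from the center of a strip.

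Choose a tame odd function $\alpha$ on $\T$ such that
\begin{gather*}
\alpha(v)=v\ \text{ on }[0,2\delta],\qquad 0\le\alpha\le3\delta\ \text{ on }[0,\tfrac12],\\
\alpha=0\ \text{ on }[\tfrac13,\tfrac12],\qquad-20\delta\le\alpha'\le1.
\end{gather*}
Let $P$ be the corresponding map (c), and put $X=Y_{m/c}PY_{-m/c}$. Then $X(\rho,v)=(\rho+\alpha(v),v)$ whenever both points satisfy $|\rho|\le1+\eta$. Conjugating a map (d) in the same way gives a rotation that equals $R_{b(v)}$ on this range.

Let $K=\lceil10\ell/\delta\rceil$, and define $a$ by $(1+a)^{2K}=\delta/w$. Then $Ka\le\ell$ and $0<a\le\delta/10$. Put $a_0=a/(1+a)$ and
\[
\Lambda=Y_{-a}X^{-1}Y_{a+a_0}XY_{-a_0}.
\]
As long as the points stay in the above range, $\Lambda(\rho,v)=(\hat\rho,\hat v)$ with
\[
\hat\rho=\rho+\alpha(v_0)-\alpha(v_1),\qquad\hat v=v+a_0\alpha(v_0)+a\alpha(v_1),
\]
where $v_0=v-a_0\rho$ and $v_1=v_0+(a+a_0)(\rho+\alpha(v_0))$. The mean value theorem and the bounds on $\alpha'$ give $|\hat\rho|\le|\rho|+90a\delta$. Since $90\ell\delta+3\delta<\eta$, the formulas apply to the first $K$ iterates of every point with $|\rho|\le1$. During these iterates $v$ moves by at most $6\ell\delta\le0.01$.

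We have $|v_0-v|,|v_1-v|\le0.6\delta$. If $|v|\le\delta$, the formulas are linear and give $\hat v=(1+a)^2v$. If $\delta\le|v|\le\frac12$, then $|v|$ does not decrease. If $0.35\le|v|\le\frac12$, then $v$ is fixed.

Let $\zeta$ be a tame function on $\T$ that equals $\sigma(v/\delta)$ for $|v|\le0.4$. The preceding paragraph shows that, on the strips,
\[
\zeta\circ\Lambda^K-\zeta=\sigma(v/w)-\sigma(v/\delta)\qquad(|v|\le\tfrac12).
\]
Now $\Lambda^{-K}R_F\Lambda^K=R_{F\circ\Lambda^K}$ for every $F$, and $\sigma(v/\delta)-v$ is a tame function on $\T$. So a product of a tame number of elementary maps is a rotation that equals $R_{\Xi/2}$ on the strips, where $\Xi(v)=\sigma(v/w)-v$ for $|v|\le\frac12$.

Conjugating by a map (a) translates $\Xi$ by a separately chosen amount on each strip. A map (b) adds a separately chosen constant on each strip. Since $\Xi(v-t)-\Xi(v-t')+t'-t$ is the $w$-indicator of $[t,t']$, the proposition follows.
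\end{proof}

\section{The Construction Process}\label{s:C}

We construct diffeomorphisms $\Phi_n$ of tori $Y_n=Y(M_n,c_n)$ such that $\Phi_{n+1}$ is a first return map of $\Phi_n$. On $Y_n$ we denote the phase by $u$, and we call the surface $u=0$ the \emph{cut}.

\subsection{Designs}
Let $M'\in\{M,2M\}$ and $2<c'\le c$, and put $\ell=Mc/(M'c')$. Let $Y'$ be the torus $(\R/M'c'\Z)\times(\R/\ell\Z)\times\T$, with middle coordinate $z$. A \emph{design} consists of the following data.
\begin{itemize}
\item A multiple $k$ of $8$ and a number $0<\lambda<1/k$. In each strip of $Y(M,c)$, \emph{slab} $j$ ($0\le j<k$) is given by the $u$-interval of length $\lambda$ centered at $(j+\frac12)/k$. Put $k'=kM/M'$. In each strip of $Y'$, \emph{slot} $j$ ($0\le j<k'$) is given by the $z$-interval of length $\lambda$ centered at $(j+\frac12)\ell/k'$. Slabs $0,1$ and the slots $j<2M/M'$ are \emph{marked}.
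\item A bijection from slabs to slots that takes marked slabs to marked slots, and a set of unmarked slot indices, called \emph{active}. Every strip must send the same number of slabs to active slots. The proportion of phases not in these slabs is the \emph{waste}.
\item A volume-preserving diffeomorphism $h:Y(M,c)\to Y'$ that acts only on $(\rho,u)$. It translates a neighborhood of each slab onto a neighborhood of its slot, and it equals $(\rho/\ell,\ell u)$ near the cut.
\end{itemize}
A map $h$ exists for every bijection. In the $(\rho,u)$-torus cut along $u=0$, the slabs are disjoint discs with connected complement. We move them by the disc theorem and correct the area on the complement by Moser's theorem. We fix one $h$ for each bijection.

Let $\mathcal D$ be a diagram of the given type. We start with $c=3$ and with $|V_0|$ strips labelled by $V_0$, and we use three kinds of designs.

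\emph{Idle.} Here $M'=M$, $c'=c$ and $h=\id$. All unmarked slots are active.

\emph{Doubling.} Here $M'=2M$ and $c'=c$. The slabs of each old strip fill two new strips, which inherit its label. All unmarked slots are active.

\emph{Mixing.} Here $M'=M=|V_{i+1}|$, $c'=(c+2)/2$ and $k=tD_i+8$, where $t$ is a multiple of $8$. The old strips are labelled evenly by $V_i$, and the new strips are labelled bijectively by $V_{i+1}$. The slots $j\ge8$ are active and receive the slabs $j\ge8$. In the new strip $v$, these slots form $D_i$ consecutive groups of $t$. Each group is filled from strips labelled by the corresponding letter of the word of $v$. This is possible because the letters occur equally often.

For $i=0,1,\dots$ in turn, list doubling designs until there are $|V_{i+1}|$ strips, and then one mixing design. Make the waste of the $j$th design on this list at most $2^{-j}$, using values of $k$ and $\lambda$ that depend only on the type. Only finitely many designs can then occur in place $j$.

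Their \emph{size} is the largest of the following numbers: $M'$, $1/\lambda$, $(1/k-\lambda)^{-1}$, $(c'-2)^{-1}$, the reciprocal widths of the neighborhoods on which $h$ is prescribed, and the $C^{j+3}$ norms of $h^{\pm1}$ and of the isotopy $g_t^{\pm1}$ for $c'$.

Let $n_0$ be a large odd integer. Assign the listed designs, in order, to odd levels $n>n_0$, waiting each time until $q_{n-2}$ exceeds the size. At every other level $n\ge n_0$ use the idle design with $k=2^{n+3}$ and $\lambda=(1-2^{-n})/k$. Then:
\begin{itemize}
\item the schedule and all numerical data depend only on the type;
\item the data of levels $n$ and $n+1$ are tame at level $n$, uniformly in $\mathcal D$;
\item the wastes are summable, and $c_n\to2$.
\end{itemize}
The finitely many inequalities needed below to define the maps hold at all levels $n\ge n_0$ if $n_0$ is large enough.

Define $\beta_n\in(0,1)$ by the continued fraction $1/\beta_n=q_n-\beta_{n+1}$. Put $\eps_n=\ell_n\beta_n$ and $w_n=\eps_n^2$. Then $\log(1/w_{n+1})$ is tame at level $n$.

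\subsection{The motion of the cards}
Fix a level $n$ and omit it from the notation. Put $\eps'=\eps_{n+1}$. Let $v_1<v_2$ be the centers of the two marked slabs of level $n+1$. \emph{Cell} $r$ of $Y'$ is the set $r\eps\le z<(r+1)\eps$. Writing $z=\eps(r+v)$ identifies a cell with $Y_{n+1}$.

Let $r_j$ be the cell containing the left end of slot $j$. Put $P_j=\lfloor\lambda/\eps\rfloor$, except that $P_0$ may be larger by one. The \emph{thresholds} of slot $j$ are
\[
a_j=\eps(r_j+v_2),\qquad b_j=\eps(r_j+P_j+v_2),
\]
except that $a_0$ is increased by $\eps\eps'$. They lie within $4\eps$ of the ends of the slot, so $h^{-1}$ gives two thresholds for each slab.

Define integers by $\nu_{n_0-1}=0$, $\nu_{n_0}=1$ and
\[
4\nu_{n+1}=\sum_j n_j,\qquad n_j=\begin{cases}4\nu_nP_j-2\nu_{n-1}&\text{if slot $j$ is marked,}\\4\nu_nP_j&\text{otherwise.}\end{cases}
\]
At odd levels, choose $P_0$ so that $\nu_{n+1}$ is even. By induction $\nu_n\equiv n\pmod2$. Doubling occurs only at odd levels, where $\nu_{n-1}$ is even, so $\nu_{n+1}$ is indeed an integer. The $n_j$ are positive, and $\nu_n\le\prod_{i<n}q_i$ is tame.

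In a strip of $Y_n$, consider the gap from the right threshold $b$ of one slab to the left threshold $a$ of the next. Let $o$ be its midpoint. Let $C$ be half the sum of the $w$-indicators of $[b,o]$ over all gaps, and let $A$ be the same sum for $[o,a]$. Put $B=-A-C$. With $\nu=\nu_n$, define maps of the card at phase $u$ by
\[
G(u)=R_{C(u)}\,g^\nu R_{B(u)}\,g^\nu R_{A(u)},\qquad W^\circ(u)=G\bigl(u+\eps(v_2-v_1)\bigr)\,G(u).
\]
Put $\Gamma(t)=R_{\sigma(t/w)/2}\,g^\nu R_{-\sigma(t/w)/2}\,g^\nu$. By Lemma~\ref{l:g}(2), $\Gamma(t)=g^{2\nu}$ for $t\le-w$ and $\Gamma(t)=\id$ for $t\ge w$. The same identity shows that near the thresholds
\begin{equation}\label{e:thr}
G(b+t)=\Gamma(t),\qquad G(a+t)=g^{2\nu}\Gamma(t)^{-1}.
\end{equation}
Away from the thresholds, $G=g^{2\nu}$ in the slabs and $G=\id$ in the gaps.

Next, for $v\in\R$ put
\[
U_n(v)=\Gamma\bigl(\eps(v-v_1)\bigr)\,\Gamma\bigl(\eps(v-v_2)\bigr),
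\]
and let $U_{n_0-1}=\id$. As $v$ increases, $U_n$ passes from $g^{4\nu}$ to $g^{2\nu}$ within distance $\eps$ of $v_1$. It then passes to $\id$ within distance $\eps$ of $v_2$.

Let $W_n$ be the diffeomorphism of $Y_n$ that fixes the collar and acts on the card at phase $u$ by
\begin{equation}\label{e:W}
W_n(u)=\begin{cases}U_{n-1}(u)\,g^{4\nu}\,U_{n-1}(u-\eps)^{-1}&\text{in the middle halves of the marked slabs,}\\W^\circ(u)&\text{elsewhere.}\end{cases}
\end{equation}
Both formulas give $g^{4\nu}$ near the ends of these middle halves, so $W_n$ is smooth. It is supported in a small neighborhood of the slabs. Hence $hW_nh^{-1}$ also acts card by card, and it is the identity between the slots.

\begin{lem}\label{l:pass}
Under iteration of $\tau_\eps hW_nh^{-1}$, a card at $z=\eps(r+v)$, $0\le v<1$, that crosses slot $j$ is transformed by
\[
U_n(v)\,g^{n_j}\,U_n(v)^{-1}\quad(j\ne0),\qquad U_n(v)\,g^{n_0'}\,U_n(v-\eps')^{-1}\quad(j=0),
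\]
where $n_0'$ denotes the value of $n_j$ for $j=0$.
\end{lem}

\begin{proof}
Only the cells $r_j,\dots,r_j+P_j$ contribute. By \eqref{e:thr}, the last one contributes $U_n(v)$. For $j\ne0$ the first one contributes $g^{2\nu}\Gamma_1^{-1}g^{2\nu}\Gamma_2^{-1}$, where $\Gamma_i=\Gamma(\eps(v-v_i))$. For every $v$ we have $\Gamma_2=g^{2\nu}$ or $\Gamma_1=\id$, so this product equals $g^{4\nu}U_n(v)^{-1}$. For $j=0$, replace $v$ by $v-\eps'$ in this cell.

If the slot is unmarked, each of the other $P_j-1$ cells contributes $g^{4\nu}$. If it is marked, the factors $U_{n-1}$ in \eqref{e:W} telescope and leave the additional factor $g^{-2\nu_{n-1}}$.
\end{proof}

\subsection{Renormalization}
Divide the slots into four consecutive groups of equal size, and let $s_1,\dots,s_4$ be the sums of the $n_j$ over the groups. Put $\kappa_i=i\nu_{n+1}-(s_1+\dots+s_i)$. The $s_i$ differ by at most $8\nu_n$, so the $\kappa_i$ are tame.

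Let $A,B,C$ now denote the functions of level $n+1$ that define the right-hand factor of $W^\circ$, and let $A^*,B^*,C^*$ be their translates in the left-hand factor. Extend $A,C,A^*,C^*$ to the collar by Proposition~\ref{p:sharp}, applied to each gap. Keep $B=-A-C$ and $B^*=-A^*-C^*$.

Using Lemma~\ref{l:elem}, we place five plugs between the slots of $Y'$, near $z=0,\ \ell/4,\ \ell/2,\ 3\ell/4,\ \ell$. Their outputs are, in this order,
\begin{equation}\label{e:out}
R_A,\quad g^{-\kappa_1}R_B\,g^{\kappa_1},\quad g^{-\kappa_2}R_{A^*}R_C\,g^{\kappa_2},\quad g^{-\kappa_3}R_{B^*}g^{\kappa_3},\quad R_{C^*}.
\end{equation}
The first lies to the right of cell $2$ and the last lies to the left of $z=\ell-\eps$. Let $E_n$ be their product, and put
\[
Z_n^0=h^{-1}E_n\tau_\eps h\,\tau_{-\beta_n}.
\]
Then $Z_n^0-\id$ is negligible. Since $h$ is linear near the cut, $Z_n^0$ is the identity there.

Let $\iota_n$ be the embedding of $\{0<v<1\}\subset Y_{n+1}$ into $Y_n$ given by cell $1$ and $h^{-1}$. We want diffeomorphisms $Z_n$, equal to the identity near the cut, such that
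\begin{equation}\label{e:Z}
Z_n=(\iota_nZ_{n+1}\iota_n^{-1})\,Z_n^0,
\end{equation}
where the conjugated map is extended by the identity. Iterating \eqref{e:Z} expresses $Z_n$ as an infinite composition of the conjugates of $Z_j^0$, $j\ge n$, by $\iota_n\cdots\iota_{j-1}$. This embedding and its inverse are tame at level $j$, because $\prod_{i<j}q_i\le q_{j-1}^2$. So the $j$th factor differs from $\id$ by an amount that is negligible at level $j$. The composition therefore converges in $C^\infty$, uniformly in $\mathcal D$, to a volume-preserving diffeomorphism, and \eqref{e:Z} holds. Define
\[
\Phi_n=Z_n\,\tau_{\beta_n}W_n .
\]
In the coordinates of $Y'$, this map applies $hW_nh^{-1}$, then $\tau_\eps$, then the plugs and a copy of $Z_{n+1}$ in cell $1$.

\begin{lem}\label{l:ren}
Every orbit of $\Phi_n$ visits cell $2$, and the first return map to this cell is $\Phi_{n+1}$. The return time is $q_n-1$ if the corresponding step of $\Phi_{n+1}$ crosses the cut, and $q_n$ otherwise.
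\end{lem}

\begin{proof}
Start in cell $2$ with phase $v$. The slots and the outputs \eqref{e:out} preserve $v$, the strips and the collar. We claim that their total effect is $W_{n+1}$. On the collar it is the rotation by $A+B+C+A^*+B^*+C^*=0$.

Suppose that $v$ lies in the middle half of a marked slab of level $n+1$. Then all outputs act trivially on the card. By Lemma~\ref{l:pass} the total effect is $U_n(v)g^{4\nu_{n+1}}U_n(v-\eps')^{-1}=W_{n+1}(v)$.

For every other $v$, the maps $U_n(v)$ and $U_n(v-\eps')$ are the same power of $g$. The four groups of slots then contribute $g^{s_1},\dots,g^{s_4}$. By the choice of the $\kappa_i$, the total effect is
\[
R_{C^*}g^{\nu_{n+1}}R_{B^*}g^{\nu_{n+1}}R_{A^*}\,R_Cg^{\nu_{n+1}}R_Bg^{\nu_{n+1}}R_A=W_{n+1}(v).
\]
This proves the claim.

Since $\ell=\eps(q_n-\beta_{n+1})$, passing through $z=\ell$ adds $\beta_{n+1}$ to the phase. In cell $1$ the map $Z_{n+1}$ is applied. The orbit is back in cell $2$ after $q_n-\lfloor v+\beta_{n+1}\rfloor$ steps.
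\end{proof}

\subsection{Identification of the model}
Put $Y=Y_{n_0}$ and $\Phi=\Phi_{n_0}$. Each $Z_n^0$ depends on finitely many words of $\mathcal D$, so $\Phi$ depends continuously on $\mathcal D$.

Call cell $r$ \emph{active} if $r_j<r<r_j+P_j$ for an active slot $j$. If $h$ sends a point of a strip of $Y_n$ into an active cell, we read its image as a point of $Y_{n+1}$. Let $\mathcal C_n\subset Y_n$ be the set of points for which this can be repeated forever. It is a union of cards. Summability of the wastes and $c_n\to2$ show that $\mathcal C_n$ has positive measure and that its relative measure in $Y_n$ tends to one.

A card in $\mathcal C=\mathcal C_{n_0}$ is specified by its sequence of strips and active cells. Conversely, each compatible sequence gives compactly nested intervals of phases, and hence one card. Group the levels so that each group ends with a mixing design, and order the cells within a group lexicographically, with the highest level most significant. The sequences then become the paths of $\mathcal D$. The integer $l_i$ is the number of active cells per letter at the mixing level, multiplied by the numbers of active cells per strip at the other levels of the group. All identifications are translations, and all strips of one level contain the same measure of $\mathcal C_n$. Thus $\mathcal C=\A\times\Sigma$ as measure spaces.

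\begin{prop}\label{p:model}
Almost every orbit of $\Phi$ visits $\mathcal C$. The first return map is $(\omega,s)\mapsto(g^{e(s)}\omega,Ss)$, also for the lifts, and the return time is a function $t(s)$. Both $e$ and $t$ depend only on the positions and the type, and $e$ satisfies Proposition~\ref{p:real}(1).
\end{prop}

\begin{proof}
Follow one turn of $\Phi_n$ from a point of cell $2$. The turn meets $\mathcal C_n$ only if this point belongs to $\mathcal C_{n+1}$, and then it meets $\mathcal C_n$ once in each active cell, in order. In that case its phase lies well inside an unmarked slab. So $U_n=\id$ there and the outputs \eqref{e:out} act trivially. On arrival in cell $r$ of slot $j$, the card has been transformed by $g^{e_n(r)}$, where
\[
e_n(r)=\sum_{j'<j}n_{j'}+4\nu_n(r-r_j).
\]

This part of the turn consists of $r-2$ steps of $\Phi_n$, none of which crosses the cut. By Lemma~\ref{l:ren}, a segment of $p$ steps of $\Phi_n$ with $p'$ crossings corresponds to $q_{n-1}p-p'$ steps of $\Phi_{n-1}$ with $p$ crossings. So the number $t_n(r)$ of corresponding steps of $\Phi$ depends only on $n$ and $r$.

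It follows that the visits to $\mathcal C$ occur in the adic order. If $s$ and $Ss$ have cell sequences $(r^{(n)})$ and $(\tilde r^{(n)})$, then
\[
e(s)=\sum_n\bigl(e_n(\tilde r^{(n)})-e_n(r^{(n)})\bigr),\qquad t(s)=\sum_n\bigl(t_n(\tilde r^{(n)})-t_n(r^{(n)})\bigr),
\]
and both sums are finite. The function $e_n$ takes values in $[4\nu_n,4\nu_{n+1}]$ and increases by at least $4\nu_n$ from one active cell to the next. Hence $e(s)\ge4\nu_{n_0}\ge1$.

Finally, $\Phi$ is a tower over $\Phi_n$ whose heights vary by a factor at most $\prod q_j/(q_j-1)<2$. The columns over $\mathcal C_n$ meet $\mathcal C$, and their total measure tends to one.
\end{proof}

\section{Transfer to Kolmogorov Diffeomorphisms}\label{s:K}

\begin{proof}[Proof of Proposition~\ref{p:real}]
\emph{The manifold.} Let $\tilde Y$ be the cover of $Y$ with $\theta\in\R$, and let $\tilde\Phi$ be the lift of $\Phi$. It commutes with $R_1$.

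The map $W_{n_0}$ does not depend on $\mathcal D$ and is isotopic to the identity, and $Z_{n_0}$ is $C^1$-close to the identity. So there are isotopies $\tilde\Phi_t$ from $\id$ to $\tilde\Phi$ that commute with $R_1$ and depend continuously on $\mathcal D$. Choose an integer $L$ such that all the $\tilde\Phi_t$, for all $\mathcal D$, move $\theta$ by at most $L-1$. Then $\tilde\Phi_tR_L$ acts freely, properly and cocompactly on $\tilde Y$. Put
\[
X_{\mathcal D}=\tilde Y/\langle\tilde\Phi R_L\rangle,
\]
and let $f_{\mathcal D}$ be the volume-preserving diffeomorphism of $X_{\mathcal D}$ induced by $R_{-1}$.

The quotients by $\tilde\Phi_tR_L$ form a smooth fibration over $0\le t\le1$, and the fiber at $t=0$ is a three-torus. Trivialize this fibration and apply Moser's theorem. Both operations can be made continuous in $\mathcal D$. We obtain a continuous family of volume-preserving diffeomorphisms $f_{\mathcal D}$ of $\T^3$, together with isotopies to a translation.

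\emph{The tower.} For $y\in\tilde Y$ with $0\le\theta(y)<1$, let $\vartheta(y)=\lfloor\theta(\tilde\Phi y)\rfloor$. In the quotient, $R_{-L-\vartheta(y)}y$ is identified with the representative of $\Phi y$ in $0\le\theta<1$. Thus $f_{\mathcal D}$ is the tower of height $L+\vartheta\ge1$ over $\Phi$. By Proposition~\ref{p:model}, it is also the tower over $\Psi$ of height
\[
\varpi(\omega,s)=L\,t(s)+\lfloor\theta(g^{e(s)}\omega)\rfloor,
\]
where $\omega$ is represented with $0\le\theta<1$. This proves (1) and (2).

\emph{The $K$ property.} Assume that $S$ is ergodic. The lift of $\mathcal C$ is $\tilde\A\times\Sigma$. Let $s$ be typical, and let $\omega,\omega'\in\tilde\A$ lie on one stable manifold of $g$. The $\tilde\Phi$-orbits of $(\omega,s)$ and $(\omega',s)$ return to $\tilde\A\times\Sigma$ at the same times. Since $e\ge1$, their distance at the $j$th return is exponentially small in $j$. By Kac's formula $t$ is integrable, so the $j$th return occurs at time $O(j)$ and the next excursion has length $o(j)$. As $\tilde\Phi$ is Lipschitz, the two orbits converge exponentially.

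The projection of $R_{-k}y$ to $X_{\mathcal D}$ equals that of $R_{Lj-k}\tilde\Phi^jy$ for every $j$. For some $j$ comparable to $k$, the latter point lies in a fixed compact set. Hence the projections of $(\omega,s)$ and $(\omega',s)$ lie on one stable manifold of $f_{\mathcal D}$. The same argument applies to unstable manifolds.

Let $B$ belong to the Pinsker algebra of $f_{\mathcal D}$, and let $\tilde B$ be its preimage in $\tilde Y$. By Fact~\ref{f:LY} and Fubini's theorem, almost every section of $\tilde B$ in $\tilde\A\times\{s\}$ is $su$-saturated for $g$. By Lemma~\ref{l:g}(4), $\tilde B\cap(\tilde\A\times\Sigma)=\tilde\A\times\Sigma_B$ mod $0$ for some set $\Sigma_B$. Invariance of $\tilde B$ under $\tilde\Phi R_L$ makes $\Sigma_B$ invariant under $S$, so $\Sigma_B$ is null or conull. Almost every orbit of $\tilde\Phi R_L$ meets $\tilde\A\times\Sigma$. Therefore $B$ is null or conull, which proves (3).
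\end{proof}

This completes the proof of Theorem~\ref{t:main}.

\section{An Application: Flows up to Time Change}\label{s:flows}

Consider a nonsingular smooth flow on a closed three-manifold that is ergodic and has positive entropy with respect to volume. It is Bernoulli or the product of a Bernoulli flow and a rotation \cite{Pe,LLS}. All such flows are isomorphic up to time change \cite{ORW}. Dimension four is entirely different.

\begin{thm}
There is a Borel assignment $T\mapsto\{\varphi_t^T\}$ of nonsingular, ergodic, volume-preserving $C^\infty$ flows of positive entropy on $\T^4$ to the elements of $\mathcal E$, such that $\{\varphi_t^T\}$ and $\{\varphi_t^{T'}\}$ are isomorphic up to a time change if and only if $T\cong T'$. In particular, this relation on such flows is neither Borel nor classifiable by countable structures.
\end{thm}

\begin{proof}
Let $\{\varphi_t^T\}$ be the suspension flow of $f_T$. The isotopies of Section~\ref{s:K} and Moser's theorem identify the mapping tori with $\T^4$, continuously in $\mathcal D(T)$. Two ergodic flows are isomorphic up to a time change exactly when their cross-sections are Kakutani equivalent \cite{Kt}. Now apply Theorem~\ref{t:main} and \cite{FRW,Hj}.
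\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} D.~V. Anosov and A.~Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).
\bibitem{BGH} P.~Berger, N.~Gourmelon and M.~Helfter, \emph{Every diffeomorphism is a total renormalization of a close to identity map}, arXiv:2210.09064.
\bibitem{BT} P.~Berger and D.~Turaev, \emph{On Herman's positive entropy conjecture}, Adv. Math. 349 (2019).
\bibitem{Bo} J.~Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 22 (2002).
\bibitem{Pr} J.~Buzzi, N.~Chandgotia, M.~Foreman, S.~Gao, F.~Garc\'ia-Ramos, A.~Gorodetski, F.~Le Ma\^itre, F.~Rodr\'iguez-Hertz and M.~Sabok, \emph{Open questions in descriptive set theory and dynamical systems}, arXiv:2305.00248.
\bibitem{Fe} J.~Feldman, \emph{New $K$-automorphisms and a problem of Kakutani}, Israel J. Math. 24 (1976).
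\bibitem{FRW} M.~Foreman, D.~Rudolph and B.~Weiss, \emph{The conjugacy problem in ergodic theory}, Ann. of Math. 173 (2011).
\bibitem{FW04} M.~Foreman and B.~Weiss, \emph{An anti-classification theorem for ergodic measure preserving transformations}, J. Eur. Math. Soc. 6 (2004).
\bibitem{FW22} M.~Foreman and B.~Weiss, \emph{Measure preserving diffeomorphisms of the torus are unclassifiable}, J. Eur. Math. Soc. 24 (2022).
\bibitem{GK} M.~Gerber and P.~Kunde, \emph{Non-classifiability of ergodic flows up to time change}, arXiv:2109.06086.
\bibitem{GKK} M.~Gerber and P.~Kunde, \emph{Non-classifiability of Kolmogorov diffeomorphisms up to isomorphism}, arXiv:2307.13823.
\bibitem{Hj} G.~Hjorth, \emph{On invariants for measure preserving transformations}, Fund. Math. 169 (2001).
\bibitem{Kt} S.~Kakutani, \emph{Induced measure preserving transformations}, Proc. Imp. Acad. Tokyo 19 (1943).
\bibitem{KRV} A.~Kanigowski, F.~Rodriguez Hertz and K.~Vinhage, \emph{On the non-equivalence of the Bernoulli and $K$ properties in dimension four}, arXiv:1612.02754.
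\bibitem{Ka79} A.~Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of Math. 110 (1979).
\bibitem{Ka80} A.~Katok, \emph{Smooth non-Bernoulli $K$-automorphisms}, Invent. Math. 61 (1980).
\bibitem{KB} A.~Katok, with the collaboration of K.~Burns, \emph{Infinitesimal Lyapunov functions, invariant cone families and stochastic properties of smooth dynamical systems}, Ergodic Theory Dynam. Systems 14 (1994).
\bibitem{Ke} A.~Kechris, \emph{On the concept of $\Pi^1_1$-completeness}, Proc. Amer. Math. Soc. 125 (1997).
\bibitem{LLS} F.~Ledrappier, Y.~Lima and O.~Sarig, \emph{Ergodic properties of equilibrium measures for smooth three dimensional flows}, Comment. Math. Helv. 91 (2016).
\bibitem{LY} F.~Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985).
\bibitem{Mo} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).
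\bibitem{Ne} J.~von Neumann, \emph{Zur Operatorenmethode in der klassischen Mechanik}, Ann. of Math. 33 (1932).
\bibitem{Or} D.~Ornstein, \emph{Bernoulli shifts with the same entropy are isomorphic}, Adv. Math. 4 (1970).
\bibitem{ORW} D.~Ornstein, D.~Rudolph and B.~Weiss, \emph{Equivalence of measure preserving transformations}, Mem. Amer. Math. Soc. 262 (1982).
\bibitem{Pe} Ya.~Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).
\bibitem{PTV} G.~Ponce, A.~Tahzibi and R.~Var\~ao, \emph{On the Bernoulli property for certain partially hyperbolic diffeomorphisms}, arXiv:1603.08605.
\bibitem{Ru79} D.~Rudolph, \emph{An example of a measure preserving map with minimal self-joinings, and applications}, J. Analyse Math. 35 (1979).
\bibitem{Ru88} D.~Rudolph, \emph{Asymptotically Brownian skew products give non-loosely Bernoulli $K$-automorphisms}, Invent. Math. 91 (1988).
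\bibitem{Sm} S.~Smale, \emph{Diffeomorphisms of the $2$-sphere}, Proc. Amer. Math. Soc. 10 (1959).
\end{thebibliography}
\end{document}
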